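\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}
\usepackage[left=1.4in,top=1.4in,right=1.4in,bottom=1.4in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\OO}{\mathscr O}
\newcommand{\EE}{\mathscr E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Hur}{H_{\mathrm{nr}}}
\newcommand{\Het}{H_{\mathrm{\acute{e}t}}}
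\newcommand{\Pf}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}

\begin{document}

\title[The integral Hodge conjecture for conic bundles]{The integral Hodge conjecture for\\ conic bundles over threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the integral Hodge conjecture in degree four for every
fourfold birational to a conic bundle over a threefold $B$ with
discriminant $\Delta$ such that $2K_B+\Delta$ is not pseudo-effective.
No assumption is made on the singularities of $\Delta$ or of the total
space. The proof attaches to a nonzero unramified class of degree three
an anisotropic quadratic form of rank eight on $B$, and rules this form
out by carrying Tsen's dimension count to second order. The bound is
sharp. Among the families of conic bundles of graded-free type over
$\P^3$, the conjecture holds for all smooth members exactly when the
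discriminant has degree at most seven or the type is $(d,0,0)$. In
every other family we write down smooth counterexamples.
\end{abstract}

\maketitle


\section{Introduction}\label{sIntroduction}

Unramified cohomology measures how far a rationally connected variety
is from being stably rational. In degree two it is the Brauer group,
which Artin and Mumford \cite{AM72} computed for conic bundles over
surfaces. In degree three it was first used by Colliot-Th\'el\`ene and
Ojanguren \cite{CTO89}. For a rationally connected complex projective
manifold $Y$, Colliot-Th\'el\`ene and Voisin \cite{CTV12} identified
this group with
\[
Z^4(Y)=\{\text{integral Hodge classes in }H^4(Y,\Z)\}/\{\text{algebraic classes}\}.
\]
So it vanishes exactly when $Y$ satisfies the integral Hodge conjecture
in degree four.

Conic bundles over threefolds are the first case in which this group is
subtle. It is zero for uniruled threefolds \cite{Vo06} and for quadric
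bundles over surfaces \cite{CTV12}. It is also zero for cubic fourfolds
\cite{Vo07} and for one-parameter families of cubic threefolds with at
most one node in each fiber \cite{Vo13}, by the geometry of
Abel--Jacobi maps, and for Gushel--Mukai fourfolds \cite{Pe22}, by
deforming objects in K3 categories. On the other hand, Schreieder
\cite{Sch19} found singular conic bundles over $\P^3$ whose resolutions
have $Z^4\neq0$. The situation is thus different from that of
$1$-cycles, where the conjecture has recently been proved for all
rationally connected varieties \cite{HW26}.

Our starting point is the work of Auel, B\"ohning, von Bothmer and
Pirutka \cite{ABBP}. They compute the unramified Brauer group of a
class of conic bundles over threefolds from the discriminant, and use a
singular example found by computer to show that the very general conic
bundle of graded-free type $(7,1,1)$ over $\P^3$ is not stably
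rational. We ask what the discriminant says about the next unramified
cohomology group. The answer is a numerical threshold (see
Corollary~\ref{cGeometric}).

\begin{theoremA}
Let $Y\to B$ be a morphism of smooth complex projective varieties with
$\dim B=3$ whose generic fiber is a conic, and let $\Delta\subset B$ be
the ramification divisor of that conic. If $2K_B+\Delta$ is not
pseudo-effective, then $\Hur^3(\C(Y)/\C,\Q/\Z)=0$, and every integral
Hodge class of degree four on $Y$ is algebraic.
\end{theoremA}

This contains the known results for cubic fourfolds, ordinary
Gushel--Mukai fourfolds and quadric surface bundles over surfaces. It
also covers every conic bundle over $\P^3$ with discriminant of degree
at most $7$, however singular. The essential, $2$-primary, part of the
proof uses neither Hodge theory nor moduli spaces, and works in any
characteristic other than $2$. The divisor $2K_B+\Delta$ is the one in
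Shokurov's criterion for the irrationality of conic bundles over
surfaces; see \cite{Sh84}, and \cite{CKPZ26} for recent progress.

Our second result shows that the threshold is exact, family by family
(see Theorem~\ref{tClassification}). A \emph{fourfold of type
$(d_1,d_2,d_3)$} is the divisor, in a $\P^2$-bundle over $\P^3$,
defined by a graded symmetric $3\times3$ matrix whose diagonal entries
have degrees $d_1\ge d_2\ge d_3\ge0$.

\begin{theoremB}
The integral Hodge conjecture in degree four holds for all smooth
complex fourfolds of type $(d_1,d_2,d_3)$ if and only if
\[
d_1+d_2+d_3\le7\qquad\text{or}\qquad d_2=d_3=0 .
\]
\end{theoremB}

The counterexamples are given by explicit equations with very general
coefficients. They include smooth conic bundles of type $(7,1,1)$, so
the family of \cite{ABBP} already has nontrivial unramified cohomology
on some of its smooth members. They also include Fano fourfolds, namely
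smooth divisors of bidegree $(3,2)$ in $\P^3\times\P^2$.

We do not decide whether the very general cubic fourfold, which
corresponds to type $(3,1,1)$, is stably rational. Theorem~A shows only
that unramified cohomology of degree three vanishes on all its
degenerations as a conic bundle.

\medskip

The paper is organized as follows. In Section~\ref{sTsen}, we prove
that a quadratic form of rank exactly $2^n$ over the function field of
an $n$-fold is isotropic if it degenerates little compared with the
anticanonical class. This is the borderline case of the Tsen--Lang
theorem.

In Section~\ref{sVanishing}, we prove Theorem~A. An unramified class on
the conic bundle comes from a class on the base, which may ramify along
surfaces of arbitrarily large degree. We lift it to the Witt ring and
add the norm form of the conic. The resulting form, viewed as a form
with values in a suitable line bundle, degenerates only along $\Delta$,
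and there with corank two. Section~\ref{sTsen} then applies.

In Section~\ref{sFirst}, we construct smooth counterexamples for all
types with $d_2>0$ and $d_1+d_2\ge8$. Here we use Pfister forms as in
\cite{CTO89}, and Schreieder's method \cite{Sch19} of proving
nonvanishing by specializing to a quadric bundle with a section. The
same ideas underlie the singular examples in \cite{Ho26} and
\cite{BBPZ26}.

Finally, in Section~\ref{sSecond}, we treat the two remaining types
$(3,3,3)$ and $(4,2,2)$ by a different construction, and deduce
Theorem~B.

\medskip

\textbf{Conventions.} Throughout, $k$ is an algebraically closed field
of characteristic different from $2$. In Sections~\ref{sFirst}
and~\ref{sSecond} we take $k=\C$. For a function field $L/k$, the group
$\Hur^i(L/k,-)$ consists of the Galois cohomology classes with zero
residue at every discrete valuation of rank one of $L$ that is trivial
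on $k$. If $L$ has a smooth projective model, it suffices by purity to
test the prime divisors on that model \cite[Thm.~4.1.1]{CT95}.


\section{Quadratic forms of rank $2^n$ over $n$-folds}\label{sTsen}

We begin with the facts about quadratic forms that we need; a general
reference is \cite{Lam05}. Let $K$ be a field containing $k$, let
$W(K)$ be its Witt ring, and let $I^n(K)$ be the $n$th power of the
fundamental ideal. Since $-1$ is a square, $2=0$ in $W(K)$. The group
$I^n(K)$ is generated by the Pfister forms
$\Pf{a_1,\dots,a_n}=\bigotimes_i\langle1,a_i\rangle$.

\begin{enumerate}
\item[(Q1)] If $K$ has transcendence degree $n$ over $k$, then every
form of rank greater than $2^n$ is isotropic \cite{La52}. In particular
$I^{n+1}(K)=0$.

\item[(Q2)] Sending $\Pf{a_1,\dots,a_n}$ to the symbol
$(a_1,\dots,a_n)$ defines an isomorphism
$e_n\colon I^n(K)/I^{n+1}(K)\to H^n(K,\Z/2)$, see \cite{OVV07}. We use
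only the cases $n\le3$, due to Merkurjev, Merkurjev--Suslin and Rost.
By the Arason--Pfister theorem, it follows that a symbol vanishes if
and only if its Pfister form is isotropic.

\item[(Q3)] If $\varphi\in I^2(K)$ is anisotropic of rank at most $6$
and $e_2(\varphi)=(a,b)$, then $\varphi=\lambda\Pf{a,b}$ in $W(K)$ for
some $\lambda\in K^\times$.
\end{enumerate}

To see (Q3), note that in rank $6$ the class $e_2(\varphi)$ would have
index $4$ by Albert's theorem \cite[Thm.~III.4.8]{Lam05}. In rank $4$
the form is similar to the norm form of the quaternion algebra with
class $e_2(\varphi)$. Rank $2$ does not occur, and in rank $0$ both
sides are zero.

\medskip

Now let $B$ be a normal projective variety of dimension $n$ over $k$
with function field $K$. Let $D\subset B$ be a prime divisor, with
valuation $v_D$, valuation ring $\OO_D$, and uniformizer $t$. There are
two residue homomorphisms $\rho_0,\rho_1\colon W(K)\to W(k(D))$. For a
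unit $u$, the class $\rho_i\langle ut^j\rangle$ is
$\langle\bar u\rangle$ if $i\equiv j \pmod 2$ and zero otherwise. By
Springer's theorem \cite[Ch.~VI, \S1]{Lam05}, a nondegenerate form
$\varphi$ decomposes over the completion of $K$ as
\begin{gather}\label{fSpringer}
\varphi\simeq\psi_0\perp t\,\psi_1\perp(\text{hyperbolic planes}),
\end{gather}
where $\psi_i$ is a diagonal form with unit coefficients whose
reduction is the anisotropic representative of $\rho_i(\varphi)$.

\begin{definition}\label{dDefect}
With this notation, put
$\delta_D(\varphi)=\min(\operatorname{rk}\psi_0,\operatorname{rk}\psi_1)$.
This number does not depend on $t$ and is zero for almost all $D$. The
\emph{degeneration divisor} of $\varphi$ is
$\delta(\varphi)=\sum_D\delta_D(\varphi)\,D$.
\end{definition}

Because of the minimum, $\delta(\varphi)$ depends only on the
similarity class of $\varphi$. The next lemma says that it is the
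discriminant of a suitable model.

\begin{lemma}\label{lModel}
Let $\varphi$ be a nondegenerate quadratic form on a $K$-vector space
$V$ of dimension $r$. There are a Weil divisor $L$ on $B$ and a
coherent subsheaf $\EE$ of rank $r$ of the constant sheaf $V$ such that
$\varphi(\EE)\subset\OO_B(L)$ and
\[
rL-2c_1(\EE)\sim\delta(\varphi).
\]
\end{lemma}

\begin{proof}
Fix $D$. Put $\epsilon_D=0$ if
$\operatorname{rk}\psi_1\le\operatorname{rk}\psi_0$, and $\epsilon_D=1$
otherwise. A multiple of a hyperbolic plane is a hyperbolic plane, and
so contains a unimodular lattice. Hence \eqref{fSpringer} gives a
lattice in the completion of $V$ on which $t^{\epsilon_D}\varphi$ is
integral, with Gram determinant of valuation $\delta_D(\varphi)$. Its
intersection with $V$ is an $\OO_D$-lattice $E_D$ with the same two
properties.

Fix a basis of $V$, with Gram determinant $g\in K^\times$. For almost
all $D$ we have $\epsilon_D=0$, and we can take for $E_D$ the lattice
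spanned by this basis. Let $\EE(U)$ be the intersection of the $E_D$
for all $D$ meeting $U$. This defines a coherent sheaf whose stalk at
the generic point of $D$ is $E_D$. Put $L=\sum\epsilon_DD$, so that
$\varphi(\EE)\subset\OO_B(L)$.

Let $-c_D$ be the valuation of the determinant of a basis of $E_D$ with
respect to the fixed basis. Then $\sum c_DD$ represents $c_1(\EE)$, and
comparing Gram determinants gives
$\delta_D(\varphi)=r\epsilon_D-2c_D+v_D(g)$.
\end{proof}

\begin{proposition}\label{pTsen}
Let $B$ be a normal projective variety of dimension $n\ge1$ over $k$,
and let $\varphi$ be an anisotropic quadratic form of rank $2^n$ over
$k(B)$. Then for every ample divisor $H$ on $B$,
\[
\bigl(2^{n-1}K_B+\delta(\varphi)\bigr)\cdot H^{n-1}\ge0 .
\]
\end{proposition}

\begin{proof}
We may assume that $H$ is very ample. For a torsion-free coherent sheaf
$\mathscr F$ of rank $s$ on $B$ and $m\gg0$, we have
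\[
h^0(\mathscr F(mH))=sH^n\frac{m^n}{n!}
+\Bigl(c_1(\mathscr F)-\frac s2K_B\Bigr)\cdot H^{n-1}\frac{m^{n-1}}{(n-1)!}+O(m^{n-2}).
\]
Indeed, the two leading coefficients of the Hilbert polynomial are
computed by Riemann--Roch on the intersection of $n-1$ general members
of $|H|$. As $B$ is normal, this is a smooth curve contained in the
locus where $B$ is smooth and $\mathscr F$ is locally free.

Take $\EE$ and $L$ as in Lemma~\ref{lModel}. Evaluating $\varphi$ gives
a map
\[
H^0(B,\EE(mH))\longrightarrow H^0(B,\OO_B(L+2mH))
\]
between finite-dimensional $k$-vector spaces, given by homogeneous
quadratic polynomials. It has no nontrivial zero because $\varphi$ is
anisotropic. Since $k$ is algebraically closed, there must be at least
as many equations as unknowns:
\[
h^0(\OO_B(L+2mH))-h^0(\EE(mH))\ge0 .
\]
As $\EE$ has rank $2^n$, the terms in $m^n$ cancel. The coefficient of
$m^{n-1}/(n-1)!$ is the intersection number of $H^{n-1}$ with
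\[
2^{n-1}\Bigl(L-\frac12K_B\Bigr)-\Bigl(c_1(\EE)-2^{n-1}K_B\Bigr)
\sim_{\Q}\frac12\bigl(\delta(\varphi)+2^{n-1}K_B\bigr),
\]
so this number is nonnegative.
\end{proof}

\begin{remark}
Comparing only the terms in $m^n$ is the proof of (Q1) by Tsen and
Lang. The Pfister form $\Pf{x_1/x_0,\dots,x_n/x_0}$ on $\P^n$ has
$\delta_D=2^{n-1}$ along each coordinate hyperplane, so equality can
occur in Proposition~\ref{pTsen}.
\end{remark}


\section{Third unramified cohomology of conic bundles over threefolds}\label{sVanishing}

Let $B$ be a normal projective threefold over $k$ with function field
$K$. Let $C$ be a smooth conic over $K$, with quaternion class
$\alpha\in H^2(K,\Z/2)$. We write $\partial_D$ for the residue map in
Galois cohomology along a prime divisor $D$.

\begin{definition}\label{dRamification}
The \emph{ramification divisor} $\Delta\subset B$ of $C$ is the reduced
sum of the prime divisors $D$ with $\partial_D\alpha\ne0$.
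\end{definition}

If $C$ is the generic fiber of a family of conics over $B$, then
$\Delta$ is contained in the discriminant of that family.

For each prime divisor $D$ we can write $\alpha=(a,b)$ with $v_D(a)=0$
and $v_D(b)\in\{0,1\}$. Define a subgroup $R_D\subset\Br(k(D))[2]$ by
\[
R_D=\begin{cases}
\{0,(\bar a,\bar b)\}&\text{if }v_D(b)=0,\\
\{(\bar a,g):g\in k(D)^\times\}&\text{if }v_D(b)=1.
\end{cases}
\]
Note that $D\subset\Delta$ if and only if $v_D(b)=1$ and $\bar a$ is
not a square.

The first assertion of the following lemma goes back to Suslin, cf.\
\cite[Appendix~A]{KRS98}. We include a proof.

\begin{lemma}\label{lDescent}
Let $\ell$ be a prime invertible in $k$, and put $A=\Q_\ell/\Z_\ell(2)$.
Every class $\xi\in\Hur^3(K(C)/k,A)$ is the pullback of a class
$\beta\in H^3(K,A)$. Any such $\beta$ satisfies $\partial_D\beta\in R_D$
for all prime divisors $D\subset B$.
\end{lemma}

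\begin{proof}
As $\xi$ has no residues at the closed points of $C$, it extends to a
class $\tilde\xi\in\Het^3(C,A)$. The Hochschild--Serre spectral
sequence gives an exact sequence
\[
H^3(K,A)\to\Het^3(C,A)\xrightarrow{\ \mathrm{tr}\ }
H^1(K,A(-1))=K^\times\otimes\Q_\ell/\Z_\ell .
\]
Let $P\in C$ be a closed point of degree at most $2$. The Gysin map
$H^1(K(P),A(-1))\to\Het^3(C,A)$ followed by $\mathrm{tr}$ is the
corestriction. This is surjective because its target is $2$-divisible.
Classes in the image of the Gysin map vanish at the generic point of
$C$, so we may assume $\mathrm{tr}(\tilde\xi)=0$. Then $\xi$ comes from
$H^3(K,A)$.

Now consider the model $ax^2+by^2=z^2$ of $C$ over $\OO_D$. Its special
fiber is generically smooth. The generic point of a component defines
an extension of $v_D$ to $K(C)$ with ramification index one. Since
$\xi$ is unramified, the Brauer class $\partial_D\beta$ dies in the
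residue field of this extension.

If $v_D(b)=0$, that field is the function field of the conic with class
$(\bar a,\bar b)$, and $\partial_D\beta\in R_D$ by Witt's theorem. If
$v_D(b)=1$, it is purely transcendental over $k(D)(\sqrt{\bar a})$. The
Brauer classes split by $k(D)(\sqrt{\bar a})$ are the symbols
$(\bar a,g)$.
\end{proof}

We can now state the algebraic form of our main result.

\begin{theorem}\label{tAlgebraic}
Let $B$ be a normal projective threefold over an algebraically closed
field $k$ of characteristic not $2$. Let $C$ be a smooth conic over
$K=k(B)$ with class $\alpha$ and ramification divisor $\Delta$. Suppose
that
\[
(2K_B+\Delta)\cdot H^2<0
\]
for some ample divisor $H$ on $B$. Then:
\begin{enumerate}
\item\label{iDivisible} every $\beta\in H^3(K,\Z/2)$ with
$\partial_D\beta\in R_D$ for all prime divisors $D\subset B$ is of the
form $\alpha\cup(\lambda)$ with $\lambda\in K^\times$;
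\item\label{iVanishing} $\Hur^3(K(C)/k,\Q_2/\Z_2(2))=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Steps 1 to 3 prove (\ref{iDivisible}), and Step 4 proves
(\ref{iVanishing}).

\medskip

\textbf{Step 1.} \emph{Lifting $\beta$ to the Witt ring.} By (Q2),
there is $\pi\in I^3(K)$ with $e_3(\pi)=\beta$. Fix a prime divisor $D$
with uniformizer $t$. We have $I^3(k(D))=0$ by (Q1), so $e_2$ is
injective on $I^2(k(D))$. We claim that
\begin{gather}\label{fResiduesPi}
\rho_0(\pi)=\rho_1(\pi)\in I^2(k(D)),\qquad
e_2(\rho_1(\pi))=\partial_D\beta .
\end{gather}
By additivity it suffices to check this for $\Pf{u_1,u_2,u_3}$ and
$\Pf{u_1,u_2,u_3t}$, where the $u_i$ are units, since every $3$-fold
Pfister form can be written in one of these ways. For the first form
all terms vanish. For the second, the two residue forms are
$\Pf{\bar u_1,\bar u_2}$ and $\bar u_3\Pf{\bar u_1,\bar u_2}$, which
agree because $I^3(k(D))=0$, and the residue of the symbol is
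$(\bar u_1,\bar u_2)$.

\medskip

\textbf{Step 2.} \emph{Adding the norm form removes the degeneration
outside $\Delta$.} Let $N$ be the norm form of $\alpha$, and let
$\varphi$ be the anisotropic form with Witt class $\pi+N$. We claim
that
\begin{gather}\label{fDefect}
\delta(\varphi)=2\Delta .
\end{gather}
Fix $D$, and write $N=\Pf{a,b}$ with $a,b$ as in the definition of
$R_D$.

Suppose first that $v_D(b)=0$. Then
$(\rho_0(N),\rho_1(N))=(\bar N,0)$, where $\bar N=\Pf{\bar a,\bar b}$.
By \eqref{fResiduesPi} and the hypothesis on $\beta$, the pair
$(\rho_0(\pi),\rho_1(\pi))$ is $(0,0)$ or $(\bar N,\bar N)$. Hence
$(\rho_0(\varphi),\rho_1(\varphi))$ is $(\bar N,0)$ or $(0,\bar N)$. In
both cases $\delta_D(\varphi)=0$.

Suppose next that $v_D(b)=1$, and take $t=b$. Both residue forms of $N$
equal $\langle1,\bar a\rangle$. We have $\partial_D\beta=(\bar a,g)$
for some $g$, so both residue forms of $\pi$ equal
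$\langle1,\bar a\rangle+g\langle1,\bar a\rangle$. Hence
\[
\rho_0(\varphi)=\rho_1(\varphi)=g\langle1,\bar a\rangle .
\]
This form is anisotropic of rank $2$ if $D\subset\Delta$, and
hyperbolic otherwise. This proves \eqref{fDefect}.

\medskip

\textbf{Step 3.} \emph{Bounding the rank.} The form $\varphi$ lies in
$I^2(K)$ and has $e_2(\varphi)=\alpha$. Its rank is even, and at most
$8$ by (Q1). If the rank were $8$, then Proposition~\ref{pTsen} and
\eqref{fDefect} would give
\[
(4K_B+2\Delta)\cdot H^2\ge0,
\]
contrary to the hypothesis. So the rank is at most $6$, and (Q3) gives
$\varphi=\lambda N$ in $W(K)$. Therefore
$\pi=\varphi+N=N\otimes\Pf{\lambda}$, and applying $e_3$ yields
$\beta=\alpha\cup(\lambda)$.

\medskip

\textbf{Step 4.} \emph{Passing to divisible coefficients.} Put
$A=\Q_2/\Z_2(2)$. A class in $H^3(K,A)$ killed by $2$ comes from
$H^3(K,\Z/2)$, and the two classes have the same residues in
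$\Br(k(D))$.

We first note that a class in $H^3(K,A)$ with zero residue along every
prime divisor of $B$ is zero. Otherwise some multiple of it has order
exactly $2$. But $K_B\cdot H^2<0$, so (\ref{iDivisible}) applies to the
split conic, and shows that this multiple vanishes.

Now let $\xi\in\Hur^3(K(C)/k,A)$, and choose $\beta$ as in
Lemma~\ref{lDescent}. All residues of $\beta$ are killed by $2$, so
$2\beta=0$ by what we just noted. Thus $\beta$ comes from a class in
$H^3(K,\Z/2)$ to which (\ref{iDivisible}) applies. Since $\alpha$ dies
in $K(C)$, we get $\xi=0$.
\end{proof}

Over $\C$ the minimal model program turns the numerical hypothesis into
a geometric one.

\begin{corollary}\label{cGeometric}
Let $Y\to B$ be a morphism of smooth complex projective varieties with
$\dim B=3$, whose generic fiber is a conic with ramification divisor
$\Delta$. If $2K_B+\Delta$ is not pseudo-effective, then
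$\Hur^3(\C(Y)/\C,\Q/\Z)=0$ and $Z^4(Y)=0$.
\end{corollary}

\begin{proof}
Let $B'\to B$ be a log resolution of $(B,\Delta)$, and let $\Delta'$ be
the ramification divisor of the conic on $B'$. It has simple normal
crossings, so $(B',\frac12\Delta')$ is klt. The divisor
$2K_{B'}+\Delta'$ pushes forward to $2K_B+\Delta$, so it is not
pseudo-effective.

By \cite[Cor.~1.3.3]{BCHM10}, some minimal model program for this pair
ends with a Mori fiber space $g\colon B''\to Z$. The program extracts
no divisors, so the transform $\Delta''$ of $\Delta'$ is the
ramification divisor of the conic on $B''$. The $\Q$-Cartier divisor
$M=-(2K_{B''}+\Delta'')$ is $g$-ample. Let $H_Z$ be ample on $Z$. For
$m\gg0$ the divisor $H=M+m\,g^*H_Z$ is ample. Moreover $M\cdot H^2$ isa polynomial in $m$ whose leading coefficient is a positive multiple of
$M^{3-\dim Z}\cdot(g^*H_Z)^{\dim Z}>0$. So Theorem~\ref{tAlgebraic}
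applies to $B''$, and the $2$-primary part of $\Hur^3$ vanishes.

For odd $\ell$, Lemma~\ref{lDescent} shows that the $\ell$-primary part
comes from $\Hur^3(\C(B)/\C,\Q/\Z)$. The threefold $B$ is uniruled, so
this group is zero by \cite{Vo06} and \cite[Thm.~1.2]{CTV12}.

Finally, $\CH_0(Y)=\CH_0(B)$ is supported on a surface. Under this
hypothesis $Z^4(Y)\simeq\Hur^3(\C(Y)/\C,\Q/\Z)$ by
\cite[Thm.~1.1]{CTV12}.
\end{proof}

Since $Z^4$ is a birational invariant, the following examples concern
arbitrary smooth projective models.

\begin{example}\label{eP3}
For $B=\P^3$ the hypothesis reads $\deg\Delta\le7$. Projection from a
line makes a cubic fourfold into a conic bundle with quintic
discriminant, so we obtain an elementary proof of Voisin's theorem
\cite{Vo07}. A quartic double fourfold with a node gives a sextic
discriminant. The types $(3,3,1)$ and $(5,1,1)$ have discriminants of
degree seven. Note that the unramified Brauer group need not vanish in
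this range: the example of \cite{HPT18} has a sextic discriminant, see
\cite[\S3]{ABBP}.
\end{example}

\begin{example}
An ordinary Gushel--Mukai fourfold is birational to a conic bundle over
a quadric threefold with discriminant cut out by a quartic, see
\cite[\S3]{DIM15}. Here $2K_B+\Delta$ has degree at most $-2$ in terms
of the hyperplane class. We recover Perry's theorem \cite{Pe22} for
these fourfolds.
\end{example}

\begin{example}
Consider a family of cubic threefolds over a curve $\Gamma$ whose
generic fiber is smooth and contains a line. It is birational to a
conic bundle over $\P^2\times\Gamma$, and $2K_B+\Delta$ has degree at
most $-1$ on a line in a general fiber. So $Z^4=0$, with no condition
on the singular fibers; compare \cite{Vo13}. Similarly, a quadric
surface bundle over a surface $S$ is birational to a conic bundle over
$\P^1\times S$, with $2K_B+\Delta$ of degree at most $-2$ on the
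rulings.
\end{example}


\section{Smooth counterexamples: 1st construction}\label{sFirst}

We now work over $\C$, and first fix notation for conic bundles of
graded-free type in the sense of \cite{ABBP}.

\begin{definition}\label{dType}
Let $d_1\ge d_2\ge d_3\ge0$ be integers of the same parity. Let $P$ be
the $\P^2$-bundle over $\P^3$ obtained as the quotient of
$\Omega=(\A^4\setminus0)\times(\A^3\setminus0)$, with coordinates
$x_0,\dots,x_3,y_1,y_2,y_3$, by the free action
\[
(s,t)\cdot(x_i,y_j)=\bigl(sx_i,\;ts^{(d_3-d_j)/2}y_j\bigr)
\]
of $\Gm^2$. A \emph{fourfold of type $(d_1,d_2,d_3)$} is a divisor
$Y_F\subset P$ defined by
\[
F=\sum_{j\le l}a_{jl}(x)\,y_jy_l,\qquad\deg a_{jl}=\frac{d_j+d_l}2 .
\]
\end{definition}

The determinant of $F$ has degree $d_1+d_2+d_3$. The projection
$Y_F\to\P^3$ is flat if the $a_{jl}$ have no common zero.

For $e\equiv d_1\pmod2$, let $\Lambda_e$ be the space of linear forms
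$L=\sum_j\ell_j(x)y_j$ with $\deg\ell_j=(d_j-e)/2$. If $g(x)$ has
degree $e$ and $L,L'\in\Lambda_e$, then $gLL'$ has type
$(d_1,d_2,d_3)$. The base locus of $\Lambda_e$ in $P$ is cut out by the
$y_j$ with $d_j\ge e$.

Both constructions rest on the next two lemmas, which adapt arguments
of \cite{CTO89} and \cite{Sch19}.

\begin{lemma}\label{lUnramified}
Let $Y_F$ be smooth and let $\beta\in H^3(\C(\P^3),\Z/2)$. Suppose that
for every prime divisor $D\subset\P^3$ along which $\beta$ ramifies, we
can write $\partial_D\beta=(u,v)$ and
\[
F|_D=M_0^2+uM_1^2+vM_2^2+uvM_3^2
\]
up to a nonzero scalar, where the $M_i$ are linear forms over $\C(D)$
spanning a space of dimension at least $2$. Then the pullback of
$\beta$ to $\C(Y_F)$ is unramified.
\end{lemma}

\begin{proof}
The form $F$ cannot vanish identically over a curve in $\P^3$.
Otherwise, at a smooth point of the curve with local equations
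$z_1=z_2=0$, we could write $F=z_1F_1+z_2F_2$. A common zero of the two
conics $F_1,F_2$ in that fiber would be a singular point of $Y_F$.

Hence every prime divisor $T\subset Y_F$ dominates either $\P^3$ or a
surface $D$, and we need only treat the case where $\beta$ ramifies
along $D$. The generic point of $T$ is the generic point of a curve in
$\P^2_{\C(D)}$, so the $M_i$ do not all vanish there. Thus $\Pf{u,v}$
is isotropic over $\C(T)$. The residue along $T$ is a multiple of the
image of $(u,v)$, so it is zero.
\end{proof}

\begin{lemma}\label{lNonzero}
Let $f_1,f_2,f_3$ generate the field $\Q(\P^3)$. Let $F_c$ be a family
of forms whose coefficients are polynomials over $\Q$ in parameters
$c\in\A^N$. Suppose that for some $c_0\in\A^N(\Q)$, the form $F_{c_0}$
is nondegenerate and isotropic over $\overline\Q(\P^3)$. If the
coordinates of $c\in\A^N(\C)$ are algebraically independent over $\Q$,
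then $(f_1,f_2,f_3)$ is nonzero over the function field of the conic
$F_c=0$.
\end{lemma}

\begin{proof}
Choose a valuation ring of $\C$ dominating the local ring of
$\overline\Q[c]$ at $c_0$, and let $k'$ be its residue field. Take its
Gauss extension to $\C(\P^3)$. The conic $F_c=0$ has smooth reduction
$F_{c_0}=0$, and this reduction has a rational point. So the valuation
extends to the function field of the conic with residue field
$k'(f_1,f_2,f_3)(z)$, where $z$ is a further variable.

The form $\Pf{f_1,f_2,f_3}$ has unit coefficients, and its reduction is
anisotropic by Springer's theorem. Hence it is anisotropic, and we
conclude by (Q2).
\end{proof}

\begin{construction}\label{cFirst}
Assume $d_2>0$ and $d_1+d_2\ge8$; in particular $d_1\ge4$. Let $I$ run
over the proper subsets of $\{0,1,2,3\}$ with $|I|\equiv d_1\pmod2$,
and write $x^I=\prod_{i\in I}x_i$. Put
\begin{gather}\label{fFirst}
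F=\sum_Ix^IL_I^2+x_0x_1x_2x_3\,h(x)\,y_1y_2 ,
\end{gather}
where $L_I\in\Lambda_{|I|}$ and $\deg h=(d_1+d_2)/2-4$. The parameters
are the coefficients of the $L_I$ and of $h$.
\end{construction}

\begin{lemma}\label{lSmoothFirst}
For general parameters, the fourfold $Y_F$ defined by \eqref{fFirst} is
smooth, and flat over $\P^3$.
\end{lemma}

\begin{proof}
The total space of the family is smooth wherever some derivative of $F$
with respect to a parameter is nonzero. By generic smoothness, a
singular point $p$ of a general member therefore satisfies
$x^IL_I=0$ for all $I$. Let $J$ be the set of $i$ with $x_i(p)=0$. Then
at $p$ we have
\begin{align}
L_I&=0&&\text{if }I\cap J=\emptyset,\label{fCondA}\\
\sum_{I\cap J=\{i\}}x^{I\setminus\{i\}}L_I^2
+\Bigl(\prod_{j\ne i}x_j\Bigr)hy_1y_2&=0&&\text{if }i\in J,\label{fCondB}
\end{align}
where the second line is $\partial F/\partial x_i=0$. We stratify $P$
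and show that, for fixed $p$, the number of independent conditions on
the parameters exceeds the dimension of the stratum of $p$.

\medskip

\fbox{Case 1.} \emph{The $d_j$ are even.} If $d_3=0$, a general
$L_\emptyset$ vanishes nowhere on the section $y_1=y_2=0$, so we may
discard that section. At all remaining points, $\Lambda_0$ and
$\Lambda_2$ are free, since $d_2\ge2$. Choose $j\notin J$. Equation
\eqref{fCondB} for the index $i$ is a nontrivial condition on
$L_{\{i,j\}}$, which occurs in no other equation. For $|J|=0,1,2,3$ we
obtain $7,5,4,4$ conditions, on strata of dimensions $5,4,3,2$.

\medskip

\fbox{Case 2.} \emph{The $d_j$ are odd and $y_1(p)\ne0$.} Both
$\Lambda_1$ and $\Lambda_3$ are free at $p$, and \eqref{fCondB} is a
nontrivial condition on $L_{\{i\}}$. We obtain $8,5,4,4$ conditions, on
strata of dimensions $5,4,3,2$.

\medskip

\fbox{Case 3.} \emph{The $d_j$ are odd and $y_1(p)=0$.} The system
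$\Lambda_1$ is still free, so we get one condition on each of the four
forms $L_{\{i\}}$. This suffices if $J\ne\emptyset$ or $y_2(p)=0$,
since those strata have dimension at most $3$. On the remaining
stratum, of dimension $4$, the equation $\partial F/\partial y_1=0$
gives the fifth condition $h(p)=0$.

\medskip

For flatness, fix $x\in\P^3$. Take $I=\emptyset$ in the even case, and
$I=\{j\}$ with $x_j\ne0$ in the odd case. The values at $x$ of the
three coefficients of $L_I$ can be chosen freely, so
$a_{11}(x)=a_{22}(x)=a_{33}(x)=0$ imposes three conditions. This
suffices on the coordinate planes. Away from them, $a_{12}(x)=0$ is a
fourth condition, on $h$.
\end{proof}

\begin{proposition}\label{pFirst}
For very general parameters in Construction~\ref{cFirst}, the class
$\beta=(x_1/x_0,\,x_2/x_0,\,x_3/x_0)$ pulls back to a nonzero element
of $\Hur^3(\C(Y_F)/\C,\Z/2)$.
\end{proposition}

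\begin{proof}
The class $\beta$ ramifies only along the four coordinate planes. Let
$\{i,j,l,m\}=\{0,1,2,3\}$, and work on the plane $x_i=0$ in the chart
$x_m=1$. There the residue of $\beta$ is $(x_j,x_l)$. In both parities,
the four monomials $x^I$ with $i\notin I$ become
$1,x_j,x_l,x_jx_l$.

The corresponding forms $L_I$ span a space of dimension at least $2$.
In the odd case, $L_{\{j\}}$ and $L_{\{l\}}$ are independent. In the
even case, $L_\emptyset$ and $L_{\{j,l\}}$ are independent. So $\beta$
becomes unramified by Lemmas~\ref{lSmoothFirst} and~\ref{lUnramified}.

The family contains the forms
\[
x_0^{d_3}y_3^2+x_0x_1x_2x_3\,h\,y_1y_2 ,
\]
which are nondegenerate and isotropic for $h\neq0$. Now apply
Lemma~\ref{lNonzero}.
\end{proof}


\section{Smooth counterexamples: 2nd construction}\label{sSecond}

There are exactly two types with $d_1+d_2+d_3\ge8$ and $d_1+d_2<8$,
namely $(3,3,3)$ and $(4,2,2)$. For these there is no room for the last
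term of \eqref{fFirst}. We replace the coordinate tetrahedron by the
union of two planes and a quadric,
\[
S=\{x_2x_3Q=0\},\qquad Q=x_0x_1-x_2x_3 .
\]
The singular locus of $S$ consists of five lines: the line $x_2=x_3=0$,
and the lines $x_i=x_j=0$ with $i\in\{0,1\}$ and $j\in\{2,3\}$. Put
\begin{gather}\label{fBetaPrime}
\beta'=\Bigl(\frac{x_2}{x_0},\ \frac{x_3}{x_0},\ \frac Q{x_2x_3}\Bigr).
\end{gather}
The three entries generate $\Q(\P^3)$. Along $x_0=0$ the last entry
restricts to the square $-1$, so there is no residue. Using $(f,f)=0$,
we can replace the last entry by $Q/x_0x_3$ or by $Q/x_0x_2$. This
gives the remaining residues:
\begin{gather}\label{fResiduesSecond}
\begin{array}{c|ccc}
D&Q=0&x_2=0&x_3=0\\ \hline
\text{chart}&x_0=1&x_3=1&x_2=1\\
\partial_D\beta'&(x_2,x_3)&(x_0,x_1)&(x_0,x_1)
\end{array}
\end{gather}

The new ingredient is the binary form
\[
\Psi(U,V)=(x_0U-x_1V)^2+4x_2x_3UV=(x_0U+x_1V)^2-4QUV .
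\]
It is a square on each component of $S$, with signs that do not match.
In this respect it resembles the conic tangent to three lines in
\cite{HPT18}. Its determinant is $4x_2x_3Q$, so over the function field
$\Psi\simeq\langle1,x_2x_3Q\rangle$.

\begin{construction}\label{cSecond}
For type $(3,3,3)$, put $F=G_1$, where
\begin{gather}\label{fG1}
G_1=x_0L_0^2+x_1L_1^2+x_2L_2^2+x_3\Psi(U,V)+x_2QM^2+x_3QN^2
\end{gather}
with $L_i\in\Lambda_1$ and $U,V,M,N\in\Lambda_3$. For type $(4,2,2)$,
put $F=G_2+c\,x_2x_3Qy_1^2$, where $c\in\C$ and
\begin{align}\label{fG2}
\begin{split}
G_2={}&\Psi(U,V)+(x_0x_3L_1^2+2x_2x_3L_1L_2+x_1x_2L_2^2)\\
&+(x_0x_2L_3^2+2x_2x_3L_3L_4+x_1x_3L_4^2)+QL_5^2+x_2x_3L_6^2
\end{split}
\end{align}
with $U,V,L_i\in\Lambda_2$. All the linear systems used here are free.
\end{construction}

\begin{lemma}\label{lSmoothSecond}
For general parameters, both fourfolds in Construction~\ref{cSecond}
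are smooth.
\end{lemma}

\begin{proof}
Smoothness is an open condition, so we may take $c=0$. Regard the
$r=7$ or $8$ linear forms as independent variables. Then $G=G_1$ or
$G_2$ defines a hypersurface in $W=(\A^4\setminus0)\times\A^r$. Let
$\Sigma$ be its singular locus.

It suffices to show that $\Sigma$ has codimension at least $6$ in $W$.
Indeed, the evaluation map $\Omega\times\{\text{parameters}\}\to W$ is
smooth, as the linear systems are free. By generic smoothness, a
general $Y_F$ is smooth outside the preimage of $\Sigma$. For general
parameters, that preimage has dimension at most $1$ in $\Omega$. It is
stable under the free action of $\Gm^2$, so it is empty.

Below we write $\partial_i$ for $\partial/\partial x_i$.

\medskip

\fbox{Case 1.} \emph{Type $(3,3,3)$.} For $i=0,1,2$, the equation
$\partial_iG_1=0$ expresses $L_i^2$ in terms of $x,U,V,M,N$. So it is
enough that the image of $\Sigma$ in the space of these variables have
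codimension at least $3$. On this image, $(U,V)$ lies in the kernel of
$x_3\Psi$, we have $x_2QM=x_3QN=0$, and
\[
\partial_3G_1=\Psi+4x_2x_3UV-x_2^2M^2+(Q-x_2x_3)N^2=0 .
\]
Over the complement of $S$, this forces $U=V=M=N=0$.

Over a smooth point of $S$ there are two independent conditions. On
$x_2=0$ they are a linear condition on $(U,V)$ and $N=0$. On $x_3=0$
they are $M=0$ and $\partial_3G_1=0$. On $Q=0$ they are a linear
condition on $(U,V)$ and $\partial_3G_1=0$.

Over the five lines, $\partial_3G_1$ is a nonzero quadratic form except
at the point $(0:0:0:1)$, which already has codimension $3$.

\medskip

\fbox{Case 2.} \emph{Type $(4,2,2)$.} The fiber of $\Sigma$ over $x$ is
cut out in the kernel of $G_2(x)$ by the quadrics $\partial_iG_2$. Each
of the three binary blocks of $G_2$ has determinant a nonzero constant
times $x_2x_3Q$. So $G_2$ has rank $8$ away from $S$. At a smooth point
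of $S$ it has rank $4$, and the term in $L_5$ or $L_6$ shows that some
$\partial_iG_2$ is nonzero on the kernel. This gives codimension at
least $1+4+1=6$.

Up to renaming variables, $G_2$ is invariant under
$x_0\leftrightarrow x_1$ and under $x_2\leftrightarrow x_3$. So the
following table covers the remaining strata; the coordinate points are
excluded from the two lines.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{|c|c|c|c|}
\hline
\text{stratum}&\text{rank}&\text{derivatives on the kernel}&\text{codim}\\ \hline
x_2=x_3=0&2&x_1L_2^2+x_0L_3^2,\quad x_0L_1^2+x_1L_4^2&\ge6\\
x_0=x_2=0&2&x_3L_1^2+x_1L_5^2,\quad x_3L_6^2+\cdots&\ge6\\
(1:0:0:0)&1&L_5^2,\quad L_3^2,\quad L_1^2&\ge7\\
(0:0:0:1)&0&L_1^2,\quad L_4^2,\quad L_6^2+\cdots&\ge6\\ \hline
\end{array}
\]
The dots stand for terms that do not involve $L_6$.
\end{proof}

\begin{proposition}\label{pSecond}
For very general parameters in Construction~\ref{cSecond}, the class
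$\beta'$ pulls back to a nonzero element of $\Hur^3(\C(Y_F)/\C,\Z/2)$.
\end{proposition}

\begin{proof}
Put $T_\pm=x_0U\pm x_1V$. In the charts of \eqref{fResiduesSecond}, the
restrictions of $F$ for type $(3,3,3)$ are
\begin{align*}
Q=0:&\quad L_0^2+x_2L_2^2+x_3T_+^2+x_2x_3L_1^2,\\
x_2=0:&\quad T_-^2+x_0L_0^2+x_1L_1^2+x_0x_1N^2,\\
x_3=0:&\quad L_2^2+x_0L_0^2+x_1L_1^2+x_0x_1M^2,
\end{align*}
and for type $(4,2,2)$ they are
\begin{align*}
Q=0:&\quad T_+^2+x_2(L_3+x_3L_4)^2+x_3(L_1+x_2L_2)^2+x_2x_3L_6^2,\\
x_2=0:&\quad T_-^2+x_0L_1^2+x_1L_4^2+x_0x_1L_5^2,\\
x_3=0:&\quad T_-^2+x_0L_3^2+x_1L_2^2+x_0x_1L_5^2 .
\end{align*}
For general parameters, the four linear forms in each line are not all
proportional. So $\beta'$ becomes unramified by
Lemmas~\ref{lSmoothSecond} and~\ref{lUnramified}.

For the nonvanishing, take $U=y_2$ and $V=y_3$, take $M=y_1$ in the
first family and $c=1$ in the second, and set all other parameters to
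zero. We obtain the forms
\[
\langle x_3,x_2Q,x_2Q\rangle\qquad\text{and}\qquad
\langle1,x_2x_3Q,x_2x_3Q\rangle .
\]
Both are nondegenerate and isotropic, so Lemma~\ref{lNonzero} applies.
\end{proof}

We can now prove Theorem~B.

\begin{theorem}\label{tClassification}
Let $d_1\ge d_2\ge d_3\ge0$ have the same parity. If
$d_1+d_2+d_3\le7$ or $d_2=d_3=0$, then $Z^4(Y)=0$ for every smooth
complex fourfold $Y$ of type $(d_1,d_2,d_3)$. In all other cases there
is a smooth $Y$ of this type with $Z^4(Y)\ne0$. If moreover
$d_1+d_2\ge8$, it can be chosen flat over $\P^3$.
\end{theorem}

\begin{proof}
If $Y$ is smooth, its generic fiber over $\P^3$ is a smooth conic, and
$\deg\Delta\le d_1+d_2+d_3$. So Corollary~\ref{cGeometric} applies when
this sum is at most $7$. If $d_2=d_3=0$, then $F|_{y_1=0}$ is a binary
form with constant coefficients. The conic then has a rational point,
and $Y$ is rational.

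In the other cases, Propositions~\ref{pFirst} and~\ref{pSecond} give a
smooth $Y$ with $\Hur^3(\C(Y)/\C,\Z/2)\ne0$. This group injects into
$\Hur^3(\C(Y)/\C,\Q/\Z)$ by the Merkurjev--Suslin theorem. As $Y$ is
rationally connected, the latter is $Z^4(Y)$ by
\cite[Thm.~1.1]{CTV12}. Flatness was proved in
Lemma~\ref{lSmoothFirst}.
\end{proof}

\begin{remark}
In our examples of types $(6,2,0)$, $(4,4,0)$ and $(4,2,2)$,
Corollary~\ref{cGeometric} forces $\deg\Delta=8$, that is,
$2K_{\P^3}+\Delta\sim0$. So in Theorem~A one cannot replace ``not
pseudo-effective'' by ``not big''.
\end{remark}

\begin{remark}
A decomposition of the diagonal specializes in smooth families
\cite{Vo15} and implies $Z^4=0$. Hence the very general fourfold of any
type with $d_2>0$ and $d_1+d_2+d_3\ge8$ is not stably rational. For
type $(7,1,1)$ this proves the theorem of \cite{ABBP} without a
computer and without a singular degeneration.
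\end{remark}


\end{document}
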